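\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm,fullpage,hyperref}

\newcommand{\IC}{\mathbb{C}}
\newcommand{\IG}{\mathbb{G}}
\newcommand{\IP}{\mathbb{P}}
\newcommand{\IQ}{\mathbb{Q}}
\newcommand{\IZ}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\La}{\Lambda}
\newcommand{\Xt}{\widetilde X}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}
\newtheorem{example}{Example}[section]

\begin{document}

\begin{center}
{\LARGE Torsion and Fundamental Groups of\\[1ex] Fibred Calabi--Yau Threefolds}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
It is shown that an abelian surface fibration on a Calabi--Yau threefold has at
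most $81$ torsion sections, and that this bound is attained. No assumption is
made on the polarisation or on the singular fibres. The proof compares theta
functions on two dual abelian surfaces. More generally, it bounds the torsion of
an abelian surface over a complex function field, containing no elliptic curve
over a quadratic extension, in terms of its Hodge bundle and conductor.

The result is then combined with an analysis of multiple fibres. If a
Calabi--Yau threefold has finite fundamental group and admits a fibration of any
kind, then the group is solvable. It has an abelian normal subgroup of order at
most $81$, with quotient in an explicit list of groups of order at most $24$.
\end{abstract}

\tableofcontents

\section{Introduction and motivation}

Which finite groups are fundamental groups of Calabi--Yau
threefolds?\footnote{Here a Calabi--Yau threefold is smooth and projective, with
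$K_X\sim0$ and $h^{0,1}=h^{0,2}=0$. A fibration is a surjective morphism, with
connected fibres, to a normal projective curve or surface.} The question
underlies the classification of free quotients of complete intersections
\cite{Braun}. It is also one reason to study Davies' hyperconifold transitions
\cite{Davies}, which replace the fundamental group by a quotient, and which gave
the first example with group $S_3$. These methods produce groups, but do not
tell us which groups are impossible.

This paper gives restrictions valid for every \emph{fibred} Calabi--Yau
threefold, a class which contains the great majority of known examples
\cite{AGNT}. The difficult case is that of abelian surface fibres. The
fundamental group is then tied to torsion points of an abelian surface over
$\IC(t)$, so one needs an analogue of Mazur's theorem on elliptic curves.

\begin{theorem}\label{th:torsion}
Let $X\to\IP^1$ be an abelian surface fibration on a Calabi--Yau threefold. Let
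$A$ be any abelian surface isogenous over $\IC(t)$ to the Albanese variety of
the generic fibre. Then $A(\IC(t))$ has at most $81$ torsion points.
\end{theorem}

The bound cannot be improved:

\begin{example}[Two Hesse pencils]
The pencil $x^3+y^3+z^3=3txyz$ defines a rational elliptic surface with
Mordell--Weil group $\IZ_3^2$. Take two copies, and identify their bases by a
general M\"obius transformation. The fibre product is one of Schoen's smooth
Calabi--Yau threefolds \cite{Schoen}, and its sections form the group $\IZ_3^4$.
\end{example}

Multiple fibres also contribute to the fundamental group, and can make it
non-abelian. Taking them into account gives the second result.

\begin{theorem}\label{th:pi1}
Let $X$ be a fibred Calabi--Yau threefold with finite fundamental group $G$.
Then $G$ is solvable. More precisely, it has an abelian normal subgroup $H$ with
$|H|\leq81$, such that $G/H$ is cyclic of order at most $6$, dihedral of order
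at most $12$, $A_4$, or $S_4$.
\end{theorem}

This falls short of a full answer to the opening question. I prove nothing about
threefolds without a fibration, and I do not claim that every group allowed by
Theorem~\ref{th:pi1} occurs. There is, however, a known example with $|H|=64$
(Example~\ref{ex:GP}).

Fibred Calabi--Yau threefolds are known to be birationally bounded, the abelian
and $K3$ cases being due to \cite{EFGMS}. So some bound in
Theorem~\ref{th:pi1} was already known to exist; the point here is solvability,
and the explicit structure. Free quotients of Schoen's threefolds were
classified in \cite{BD}.

Theorem~\ref{th:torsion} belongs to a line of argument which goes back to Frey
and to Hindry and Silverman \cite{HS}: places of bad reduction limit the amount
of torsion. Looper and Yap \cite{LY} carried this to abelian varieties of every
dimension, and proved uniform boundedness over complex function fields. They
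measure the effect of a bad place by a determinant of sections, evaluated on the
identity component of the N\'eron model, and I do the same. Bounds in terms of
Szpiro ratios appear in \cite{GG}, and the semistable case of toric rank one
over $\IC(t)$ is treated in \cite{Gu}. I also use the slope method \cite{Bost}
and the Seshadri estimate of \cite{BS}. The second moment of a Voronoi cell,
which appears below, is familiar from \cite{dJS}. What is needed here is to
evaluate every local contribution, without assuming semistability, accurately
enough to reach the optimal constant.

Section~\ref{sec:background} collects the required facts about abelian surfaces
over a curve. Section~\ref{sec:inequality} proves the general torsion
inequality, Theorem~\ref{th:inequality}. The two theorems above are deduced in
Section~\ref{sec:CY}, and Section~\ref{sec:examples} contains examples.

\subsubsection*{Notation}

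$B$ is a smooth projective complex curve, with function field $F$. At a point
$v\in B$ we write $F_v=\IC((t))$, with $\log|t|=-1$. A general fibre of a
fibration on $X$ is denoted by $X_b$, and $\Xt$ is the universal cover.

\section{Abelian surfaces over a curve}\label{sec:background}

\subsection{Lattices}

Let $A$ be an abelian surface over $F$. Let $V=H_1(A_b,\IQ)$, with monodromy
group $\Gamma$ and local monodromies $T_v$. The \emph{conductor} is
\[
 c=\sum_v c_v~,\qquad c_v=\operatorname{rank}(T_v-1)~.
\]
Let $\cA\to B$ be the identity component of the N\'eron model. The \emph{Hodge
bundle} $\omega$ is the conormal bundle of its zero section, and $\mu\geq0$
denotes the largest slope of a subbundle of $\omega$. In characteristic zero,
isogenies extend to \'etale maps of N\'eron models, so $c$ and $\omega$ are
isogeny invariants.

Surfaces isogenous to $A$ over $F$ correspond to $\Gamma$-invariant lattices
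$\La\subset V$; write $A_\La$ for the surface with first homology $\La$. Finite
subgroups of $A_{\La'}(F)$ correspond to invariant lattices $\La\supset\La'$
such that
\begin{equation}\label{eq:constant}
 (\gamma-1)\La\subset\La'\quad\text{for all }\gamma\in\Gamma~.
\end{equation}

Fix a polarisation, regarded as an invariant alternating form $E$ on $V$. It
gives an ample $\IQ$-class $\theta$ on each $A_\La$, with $\theta^2=2N$. Here
$N=N(\La)$ is the Pfaffian of $E$ on $\La$. Pfaffians will always be taken in
absolute value.

\subsection{Bad fibres}\label{sec:bad}

Fix $A=A_\La$ and a point $v$. Write $T=T_v$, and let $\cG$ be the fibre of
$\cA$ at $v$. By \cite{SGA}, $H_1(\cG,\IZ)=\La^T$, and the cocharacter lattice
$Y$ of the maximal torus of $\cG$ is the radical of $E$ on $\La^T$. So if $\cG$
has toric rank $u$ and unipotent rank $u'$, then $c_v=u+2u'$. When $0<c_v<4$
there are four possibilities:
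\begin{center}
\begin{tabular}{|c|l|c|}
\hline
Type & $\cG$ & $c_v$\\ \hline
(a) & extension of an elliptic curve by $\IG_m$ & 1\\
(b) & $\IG_m^2$ & 2\\
(c) & extension of an elliptic curve by $\IG_a$ & 2\\
(d) & $\IG_m\times\IG_a$ & 3\\ \hline
\end{tabular}
\end{center}

After adjoining a root of $t$, the surface has a semi-abelian model $\cA'$. The
original N\'eron model is the Galois-fixed part of the Weil restriction of the
new one \cite{Edixhoven}. In types (c) and (d), linearising the Galois action
therefore shows that near any section, the natural map from $\cA$ to $\cA'$ is
\begin{equation}\label{eq:dilate}
 (x_1,x_2)\mapsto(z_1,z_2)=(x_1,t^\alpha x_2)~,\qquad 0<\alpha<1~.
\end{equation}
Here $x_2$ restricts to an affine coordinate on a coset of $\IG_a$. The
eigenvalues of $T$ are $1,1,e^{\pm2\pi i\alpha}$. Since $T$ is integral, the
possible values of $\alpha$ and $D:=|1-e^{2\pi i\alpha}|^2$ are
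\begin{equation}\label{eq:alpha}
\begin{array}{c|ccccccc}
 \alpha&1/6&1/4&1/3&1/2&2/3&3/4&5/6\\ \hline
 D&1&2&3&4&3&2&1
\end{array}
\end{equation}
In every case, $\alpha^2/D\geq1/36$.

\subsection{Two norms on theta functions}

Choose $k_0$ such that $k_0\theta$ is the class of a symmetric line bundle $L$
on $A$, trivialised at the origin. We let $k$ tend to infinity through the
values $k_0l^2$, and put
\[
 L_k=L^{l^2}\cong[l]^*L~,\qquad W_k=H^0(A,L_k)~,\qquad r=\dim W_k=k^2N~.
\]
There is a unique extension $\cL_k$ of $L_k$ to $\cA$ which is trivialised along
the zero section. At each $v$ we have two norms on $W_k\otimes F_v$:
\[
 |s|_v=\exp(-\operatorname{ord}_{\cG}s)~,\qquad
 \|s\|_v=\sup_{x\in A(\overline{F}_v)}\|s(x)\|_{\rm can}~.
\]
The second uses the canonical metric, for which $[2]^*L_k\cong L_k^4$ is an
isometry. This isomorphism extends over $\cA$ and $\cA'$, so on their integral
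points the canonical metric is the model metric. Thus $|s|_v\leq\|s\|_v$, with
equality at places of good reduction.

\begin{definition}
Let $\eta$ be a non-zero element of $\bigwedge^rW_k$, which carries the induced
norms. The \emph{gain} at $v$ is
\[
 m_v(\La)=\liminf_{k\to\infty}\frac1{kr}\log\frac{\|\eta\|_v}{|\eta|_v}~\geq0~.
\]
\end{definition}

\section{The torsion inequality}\label{sec:inequality}

\begin{theorem}\label{th:inequality}
Let $A$ be an abelian surface over $F$ with $c>0$. Suppose that it has no
elliptic subgroup defined over an extension of $F$ of degree at most two. Then
every finite subgroup of $A(F)$ has order
\[
 n\leq\max\Big\{16,\Big(\frac{24\mu}{c}\Big)^4\Big\}~.
\]
\end{theorem}

The hypotheses are isogeny invariant, and are assumed throughout this section.
We will bound the total gain from above, and each local gain from below. Neither
bound mentions torsion. The number $n$ appears when they are applied to two
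lattices at once.

\subsection{The global bound}

\begin{lemma}\label{lem:global}
For every invariant lattice,
\[
 \Big(\sum_vm_v(\La)\Big)^2\leq\sigma\,\mu^2N(\La)~,
\]
where $\sigma=25/28$ if $A$ is geometrically simple, and $\sigma=25/27$
otherwise.
\end{lemma}

\begin{proof}
The direct image of $\cL_k$ is a vector bundle $\cW_k$ on $B$, of degree
$-\sum_v\log|\eta|_v$. We estimate this degree in two ways.

Fix a non-zero $s\in W_{k_0}$. The section $[l]^*s\in W_k$ has the same norms
$\|\cdot\|_v$ as $s$. Over a finite extension of $F$, the finite Heisenberg
group of $L_k$ acts irreducibly on $W_k$ by isometries, so the translates of
$[l]^*s$ contain a basis. The supremum norms commute with finite extensions of
$F_v$, because the projections to Galois eigenspaces do not increase norms.
Hadamard's inequality and the product formula now give
$\sum_v\log\|\eta\|_v\leq r\sum_v\log\|s\|_v$. Hence
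\[
 \sum_vm_v\leq\liminf\frac{\deg\cW_k}{kr}~.
\]

Now filter $\cW_k$ by order of vanishing along the zero section. The $j$-th
graded piece is a subsheaf of $\operatorname{Sym}^j\omega$, so has slope at most
$j\mu$. Therefore $\sum_vm_v\leq\mu S$, where $S$ is the limiting mean of $j/k$,
weighted by the ranks of the pieces.

To estimate $S$, work over $\overline F$. By \cite{LM}, it is the mean of the
first coordinate $x$ on an infinitesimal Newton--Okounkov polygon of $\theta$ at
the origin. The length $h(x)$ of a vertical slice of this polygon is concave on
its support, and has integral $\theta^2/2$. It equals $x$ for
$0\leq x\leq\epsilon$, where $\epsilon$ is the Seshadri constant.

Take $0<\epsilon_0\leq\epsilon$. Let $h_0$ be the piecewise linear function with
vertices $(0,0)$, $(\epsilon_0,\epsilon_0)$ and $(\theta^2/\epsilon_0,0)$,
extended by zero. It has the same integral as $h$, and agrees with $h$ up to
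$\epsilon_0$. By concavity, $h-h_0$ is then non-negative up to some point, and
non-positive afterwards. So
\begin{equation}\label{eq:S}
 S\leq\frac13\Big(\epsilon_0+\frac{\theta^2}{\epsilon_0}\Big)~.
\end{equation}

Finally, let $C$ be an irreducible curve of multiplicity $m\geq1$ at the origin.
If $C$ is not elliptic, its geometric genus is at least two, so
$C^2\geq m^2-m+2\geq\frac78m^2$. The Hodge index theorem gives
$(\theta\cdot C/m)^2\geq\frac78\theta^2$, as in \cite{BS}.

If $C$ is elliptic, then by hypothesis it has three distinct Galois conjugates.
They have the same degree and their sum has square at least six, so
$(\theta\cdot C)^2\geq\frac23\theta^2$.

We may thus take $\epsilon_0^2=\frac78\theta^2$ in the geometrically simple
case, and $\epsilon_0^2=\frac23\theta^2$ otherwise. Substituting in
\eqref{eq:S}, with $\theta^2=2N$, gives $S^2\leq\sigma N$.
\end{proof}

\subsection{The local bound}

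Fix $v$, and drop it from the notation for the norms. Let $T_{\rm u}$ be the
unipotent part of $T$. The monodromy pairing on $Y\otimes\IQ$ is the positive
definite form
\[
 Q(y)=|E(y,\gamma)|~,\quad\text{where }(\log T_{\rm u})\gamma=y~.
\]
Let $Q^*$ be the dual form. The maximal torus acts on $H^0(\cG,\cL_k)$, which
splits into weight spaces indexed by $\chi\in Y^\vee$.

\begin{lemma}\label{lem:growth}
Suppose that $0<c_v<4$ and $|s|=1$. Let $\bar s_\chi$ be a non-zero weight
component of the restriction of $s$ to $\cG$. Then
\[
 \log\|s\|\geq\frac{Q^*(\chi)}{2k}+\alpha j~,
\]
where $j$ is the degree of $\bar s_\chi$ on a general coset of $\IG_a$. The last
term is omitted in types {\rm(a)} and {\rm(b)}.
\end{lemma}

\begin{proof}
Raynaud's uniformisation \cite{BL} covers $A$, after extending $F_v$, by an
extension of an abelian scheme by a torus. This cover has the same formal
completion as $\cA'$. The pull-back of $L_k$ comes from the abelian scheme, and
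the canonical metric is the resulting model metric multiplied by
$\exp(-kQ(y)/2)$. Here $y$ is the valuation vector of the point \cite{Gubler};
we only need $y\in Y\otimes\IQ$.

Expand $s=\sum s_\chi$ under the subtorus with cocharacter lattice $Y$. The
maximal torus of $\cG$ lifts to the formal completion of $\cA$, compatibly with
the map to $\cA'$, so $s_\chi$ reduces to $\bar s_\chi$.

Let $M_\chi$ be the supremum of $s_\chi$ on the integral points of $\cA'$. In
the coordinates \eqref{eq:dilate}, some monomial $x_1^ix_2^j$ occurs in $s_\chi$
with unit coefficient. The coefficient of $z_1^iz_2^j$ then has absolute value
$e^{\alpha j}$, so $\log M_\chi\geq\alpha j$. In types (a) and (b) we simply
have $M_\chi\geq1$.

Now translate the integral points by an element of the subtorus with valuation
$y$. The supremum of $s$ on this translate dominates that of each weight
component, so
\[
 \log\|s\|\geq\log M_\chi-\chi(y)-\tfrac12kQ(y)~.
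\]
Maximising over $y$ gives the result.
\end{proof}

The bilinear form
\[
 \psi(x,x')=E\big((T-1)x,x'\big)
\]
has $V^T$ as both its left and right kernel. Let $\Delta_v(\La)$ be the absolute
value of its determinant on $\La/\La^T$. The lattice enters our local bound only
through this number.

\begin{lemma}\label{lem:local}
If $0<c_v<4$, then $m_v(\La)\geq w_v\,\Delta_v(\La)^{1/c_v}$, where
\[
\begin{array}{c|cccc}
 \text{Type}&\rm(a)&\rm(b)&\rm(c)&\rm(d)\\ \hline
 \rule{0pt}{4.5ex}w_v&\dfrac1{24}&\dfrac5{36\sqrt3}&\dfrac{\alpha}{2\sqrt D}
 &\dfrac35\Big(\dfrac{9\alpha^2}{32D}\Big)^{1/3}
\end{array}
\]
\end{lemma}

\begin{proof}
Over a complete discretely valued field, any two norms have a common orthogonal
basis $s_1,\ldots,s_r$. Normalise it by $|s_i|=1$, so that
$\log(\|\eta\|/|\eta|)=\sum_i\log\|s_i\|$. The restrictions of the $s_i$ to
$\cG$ are linearly independent. By Lemma~\ref{lem:growth}, those with
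$\log\|s_i\|\leq kx$ lie in the subspace of $H^0(\cG,\cL_k)$ on which
\[
 \frac{Q^*(\chi)}{2k}+\alpha j\leq kx~.
\]
If this subspace has dimension at most $k^2\nu(x)+O(k)$, it follows that
\begin{equation}\label{eq:count}
 m_v\geq\int_0^\infty\max\Big\{0,1-\frac{\nu(x)}N\Big\}\,dx~.
\end{equation}
This handles three of the four types. Recall that the first Chern class of
$\cL_k|_\cG$ is the restriction of $kE$ to $\La^T$.

\medskip\noindent\underline{Type (a)}\\
Let $y$ generate $Y$, and let $\gamma\in\La$ generate $\La/\La^T$. Put
$\delta=|E(y,\gamma)|$ and $\beta=|\psi(\gamma,\gamma)|=\Delta_v$, so that
$Q(y)=\delta^2/\beta$. If $d$ is the Pfaffian of $E$ on $\La^T/Y$, then
$N=d\delta$.

Each weight space consists of the sections of a line bundle of degree $kd$ on
the elliptic quotient of $\cG$. The allowed weights satisfy
$|\chi(y)|\leq k\delta\sqrt{2x/\beta}$. Thus $\nu(x)/N=\sqrt{8x/\beta}$, and
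\eqref{eq:count} gives $m_v\geq\beta/24$.

\medskip\noindent\underline{Type (c)}\\
There is an orthogonal decomposition $V=V^T\oplus V'$. Let $d$ be the Pfaffian
on $\La^T$, and $d'$ the Pfaffian on the projection of $\La$ to $V'$. Then
$N=dd'$ and $\Delta_v=Dd'^2$.

The group $\cG$ is a $\IG_a$-torsor over an elliptic curve, and $\cL_k|_\cG$ is
pulled back from a line bundle of degree $kd$. Each allowed value of $j$
therefore contributes at most $kd$ dimensions. Thus $\nu(x)/N=x/(\alpha d')$,
and $m_v\geq\alpha d'/2$, as required.

\medskip\noindent\underline{Type (d)}\\
Write $V=V_1\oplus V'$ orthogonally, where $V_1$ is the generalised eigenspace
for the eigenvalue one. Let $y$ generate $Y=\La^T$. Let $\gamma\in\La$ generate
$\La/(\La\cap y^\perp)$, and let $\gamma_1$ be its component in $V_1$. Put
$\delta=|E(y,\gamma)|$ and $\beta=|\psi(\gamma_1,\gamma_1)|$, and let $d'$ be
the Pfaffian on $(\La\cap y^\perp)/Y$. Then
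\[
 Q(y)=\delta^2/\beta~,\qquad N=\delta d'~,\qquad\Delta_v=\beta Dd'^2~.
\]
On $\IG_m\times\IG_a$ there is one monomial for each pair $(\chi,j)$. So
$\nu(x)$ is the area of the region
$\{(p,q):q\geq0,\ \beta p^2/(2\delta^2)+\alpha q\leq x\}$, which gives
\[
 \frac{\nu(x)}N=\frac{4x}{3\alpha d'}\sqrt{\frac{2x}\beta}
 =\Big(\frac x{x_0}\Big)^{3/2},\qquad
 x_0=\Big(\frac{9\alpha^2\Delta_v}{32D}\Big)^{1/3}.
\]
The integral in \eqref{eq:count} is $3x_0/5$.

\medskip\noindent\underline{Type (b)}\\
Here counting weights is slightly too weak, so we use the periodicity of theta
functions. Put $\overline\La=\La/Y$. The form $E$ gives an isomorphism
$\phi:\overline\La\otimes\IQ\to Y^\vee\otimes\IQ$, with
$Q^*(\phi x)=|\psi(x,x)|$.

There is a standard basis of $W_k\otimes F_v$, consisting of one theta series
$s_\xi$ for each coset $\xi\in Y^\vee/k\phi(\overline\La)$, with Fourier support
in $\xi$. These are eigenvectors, with distinct characters, for a finite
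subgroup of the torus which acts by isometries. They are therefore orthogonal
for $\|\cdot\|$. Normalise them by $|s_\xi|=1$. Hadamard's inequality for
$|\cdot|$, and Lemma~\ref{lem:growth}, give
\[
 \log\frac{\|\eta\|}{|\eta|}\geq\sum_\xi\min_{\chi\in\xi}\frac{Q^*(\chi)}{2k}~.
\]
After division by $kr$, this is a Riemann sum. It tends to half the mean of
$|\psi(x,x)|$ over the Voronoi cell of $\overline\La$, which has area
$\Delta_v^{1/2}$. Among plane lattices of unit covolume, this half-mean is
smallest for the hexagonal lattice, where it equals $5/(36\sqrt3)$
\cite[Chapter~2]{CS}.
\end{proof}

\subsection{Duality}

\begin{proof}[Proof of Theorem~\ref{th:inequality}]
Let $\La\supset\La'$ be invariant lattices of index $n$ satisfying
\eqref{eq:constant}. If $c_v=4$ for some $v$, then
$n\leq|\det(T_v-1)|\leq16$, since the eigenvalues are roots of unity. So assume
that there is no such place.

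Define a second invariant lattice by
\[
 \La^\dagger=\{x\in V~|~E(\La',x)\subset\IZ\}~.
\]
Then $N(\La^\dagger)=1/N(\La')$, so $N(\La)N(\La^\dagger)=1/n$.

By \eqref{eq:constant}, the form $\psi$ at each place is integral on
$\La\times\La^\dagger$. Its determinant between the images of these lattices in
$V/V^{T_v}$ is a non-zero integer, whose square is
$\Delta_v(\La)\Delta_v(\La^\dagger)$. Lemma~\ref{lem:local} therefore gives
$m_v(\La)m_v(\La^\dagger)\geq w_v^2$ at each bad place. By the Cauchy--Schwarz
inequality and Lemma~\ref{lem:global},
\begin{equation}\label{eq:main}
 \Big(\sum_vw_v\Big)^2\leq\Big(\sum_vm_v(\La)\Big)\Big(\sum_vm_v(\La^\dagger)\Big)
 \leq\frac{\sigma\mu^2}{\sqrt n}~.
\end{equation}
It remains to check that $(24w_v/c_v)^2\geq\sigma$ at every bad place, for then
\eqref{eq:main} gives $\sqrt n\leq(24\mu/c)^2$. Using $\alpha^2/D\geq1/36$, the
values of $(24w_v/c_v)^2$ in types (a) to (d) are at least
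\[
 1~,\qquad\frac{25}{27}~,\qquad1~,\qquad
 \frac{576}{25\cdot128^{2/3}}=0.907\ldots
\]
All four exceed $25/28=0.892\ldots$, which settles the geometrically simple
case.

Otherwise $\sigma=25/27$, and only type (d) needs attention. Over $\overline F$
the surface contains three distinct elliptic subgroups, so is isogenous to the
square of an elliptic curve. At a place of type (d), its semistable reduction is
therefore a two-dimensional torus. The monodromy acts on the cocharacter lattice
of this torus with an eigenvalue $1$, so the other eigenvalue is $-1$. Thus
$\alpha=1/2$ and $D=4$, and $(24w_v/c_v)^2=1.55\ldots>\sigma$.
\end{proof}

\section{Fibred Calabi--Yau threefolds}\label{sec:CY}

\subsection{Torsion sections}

Let $f:X\to\IP^1$ be an abelian surface fibration on a Calabi--Yau threefold,
and let $A$ be the Albanese variety of the generic fibre.

\begin{lemma}\label{lem:CY}
We have $\omega^\vee\cong R^1f_*\cO_X\cong\cO(-1)^{\oplus2}$, and $c\geq8$.
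\end{lemma}

\begin{proof}
The sheaves $R^if_*\cO_X$ are locally free and birationally invariant, and
$R^2f_*\cO_X\cong\cO(-2)$ \cite{Kollar}. Both $R^1f_*\cO_X$ and $\omega^\vee$
are obtained by taking Galois invariants of the Lie algebra bundle after a
semistable base change \cite{Kollar,Edixhoven}, so they are isomorphic. Since
$h^{0,1}=h^{0,2}=0$, the Leray spectral sequence shows that this rank-two bundle
has no cohomology. It is therefore $\cO(-1)^{\oplus2}$.

As $b_1(X)=0$, the invariant cycle theorem gives $V^\Gamma=0$. Let $\iota$ be
the inclusion of the locus of smooth fibres into $\IP^1$. Computing the Euler
characteristic then gives $\dim H^1(\IP^1,\iota_*V)=c-8$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:torsion}]
We have $\mu=1$ and $c\geq8$. So Theorem~\ref{th:inequality} gives the bound
$3^4$ whenever it applies. Two cases remain, and in both we use the fact that a
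rational elliptic surface has at most nine torsion sections \cite{OS}.

Suppose that $A$ contains an elliptic curve $C$ over $F$. Then $\omega$ is the
sum of the Hodge line bundles of $C$ and $A/C$, so each has degree one. Both
curves are generic fibres of rational elliptic surfaces, and $A$ has at most
$9\cdot9$ torsion points.

Suppose instead that $A$ is simple over $F$, but contains an elliptic curve $C$
over a double cover $B'\to\IP^1$. Then $A$ is isogenous to the Weil restriction
of $C$. Weil restriction commutes with N\'eron models, so $\omega^\vee$ is the
direct image of $\lambda^{-1}$, where $\lambda$ is the Hodge line bundle of $C$.
Hence $\lambda^{-1}$ has no cohomology, and $0\leq\deg\lambda=1-g(B')$.

If $g(B')=0$, then $C$ again gives a rational elliptic surface. If $g(B')=1$,
then $\lambda$ is non-trivial of degree zero. In that case $C$ is isotrivial
with non-trivial monodromy, and has at most four torsion sections. The same
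bounds hold for $A/C$, which is isogenous to the conjugate of $C$. So $A$ has at
most $81$ torsion points, even over $\IC(B')$.
\end{proof}

\subsection{Multiple fibres}

The multiplicity of a fibre will mean the greatest common divisor of the
multiplicities of its components. We will repeatedly use the following form of
the holomorphic Lefschetz formula. If a finite group acts freely on a projective
scheme $Z$, then $\sum(-1)^iH^i(Z,\cO_Z)$ is a multiple of the regular
representation. In particular, it vanishes if $\chi(\cO_Z)=0$.

\begin{lemma}\label{lem:multiple}
Suppose that $f$ has a fibre of multiplicity $m>1$ at $v$. Then $A$ has type
{\rm(c)} or {\rm(d)} at $v$, with $\alpha\geq1-1/m$. In particular, $m\leq6$.
\end{lemma}

\begin{proof}
Near $v$, put $t=\tau^m$ and normalise the base change. This gives an \'etale
$\IZ_m$-cover, with a fibration $f'$ and an invariant holomorphic volume form
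$\Omega$. The sheaves $R^if'_*\cO$ are locally free, so commute with restriction
to the central fibre.

Let $\rho$ be the character by which $\IZ_m$ acts on $\tau$. The line bundle
$R^2f'_*\cO$ is generated by the dual of $\Omega/d\tau$, which also has
character $\rho$. By the Lefschetz formula, $R^1f'_*\cO$ has generators
$\xi_1,\xi_2$ with characters $1,\rho$. Its invariant part $R^1f_*\cO$ is
generated by $\xi_1$ and $\tau^{m-1}\xi_2$.

So the map from the Lie algebra of $\cA$ to that of $\cA'$ takes a basis vector
to a multiple of $t^{1-1/m}$. The reduction is therefore not semistable. If
$c_v<4$, then \eqref{eq:dilate} gives $\alpha\geq1-1/m$, and \eqref{eq:alpha}
gives $m\leq6$.

If $c_v=4$, then $T_v-1$ is surjective on the torsion of $A(\overline F_v)$, so
$H^1(F_v,A)=0$. The generic fibre of $f$ then has an $F_v$-point, and the fibre
at $v$ has a reduced component, contrary to assumption.
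\end{proof}

Multiplicity five is allowed, so the icosahedral group cannot be excluded by
this local argument. It is ruled out globally:

\begin{lemma}\label{lem:235}
The fibration $f$ cannot have three fibres of multiplicities $2$, $3$ and $5$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:multiple} and \eqref{eq:alpha}, the values of $\alpha$ at
these places would be at least $\frac12,\frac23,\frac56$, which sum to two.

Consider the Hodge bundle after a semistable base change, and divide its degree
by the degree of the cover. The result is non-negative. It is obtained from
$\deg\omega=2$ by subtracting a positive amount at each non-semistable place,
and this amount is $\alpha$ in types (c) and (d). So the result is zero, and all
other places are semistable.

Degree zero means that $A$ is isotrivial, so no fibre has a toric part. The
other places therefore have good reduction, and our three have type (c). Thus
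$c=6$, contradicting Lemma~\ref{lem:CY}.
\end{proof}

\subsection{The fundamental group}

Now assume that $G=\pi_1(X)$ is finite. Every connected cover of $X$ is then
Calabi--Yau. For a fibration over $\IP^1$ there is an exact sequence \cite{CKO}
\begin{equation}\label{eq:pi1}
 \pi_1(X_b)\to G\to\pi_1^{\rm orb}(\IP^1)\to1~,
\end{equation}
where the orbifold orders are the multiplicities of the fibres.

We first dispose of the other two kinds of fibration. This is a short
consequence of known results, included for completeness.

\begin{lemma}\label{lem:other}
If $X$ has a $K3$ or genus one fibration, then $G$ is abelian, of order at most
nine.
\end{lemma}

\begin{proof}
For $K3$ fibres, the Lefschetz formula shows that every multiplicity divides
$\chi(\cO_{X_b})=2$. Since $G$ is finite, \eqref{eq:pi1} gives
$G\subset\IZ_2^2$.

For genus one fibres, \cite[Appendix~A]{Nakayama} gives a birational minimal
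model which is equidimensional over a surface $S$, with $(S,\Theta)$ log
terminal and $K_S+\Theta\sim_\IQ0$ for some $\Theta\geq0$. Flops preserve
smoothness \cite{Flops}, so we may replace $X$ by this model. By Kodaira's
canonical bundle formula there are no multiple fibres over curves in $S$. Hence
$\pi_1(X_b)\to G\to\pi_1(S_{\rm reg})\to1$ is exact.

Locally $S=\IC^2/P$, with $P$ acting freely away from the origin. By purity, the
normalised pull-back of $X$ to $\IC^2$ is \'etale over $X$. It is flat over
$\IC^2$, and the first direct image of its structure sheaf is the canonical
bundle of $\IC^2$, equivariantly. The Lefschetz formula on the central fibre
gives $P\subset SL(2,\IC)$, so $S$ has Du Val singularities. Also
$\Theta\neq0$, since otherwise the index-one cover of $S$ would give an \'etale
cover of $X$ with a non-zero holomorphic two-form.

Let $\Xt\to\widetilde S$ be the Stein factorisation. The kernel of
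$G\to\pi_1(S_{\rm reg})$ acts by translations on its general fibres. The
preimage of a general ample curve $C\subset\widetilde S$ is a surface with
$\chi(\cO)=-K_{\widetilde S}\cdot C>0$. The kernel acts freely on this surface,
and trivially on the cohomology of its structure sheaf, so is trivial.

Finally, run the minimal model program on $S$. Each step contracts a curve to a
smooth point, and leaves $\pi_1(S_{\rm reg})$ unchanged. If it ends with a
Gorenstein del Pezzo surface of rank one, this group is abelian of order at most
nine \cite{MZ}. Otherwise it ends with a $\IP^1$-fibration over $\IP^1$. Since
the canonical class is Cartier, the fibres have multiplicity at most two, and
again $G\subset\IZ_2^2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:pi1}]
The general fibre has trivial canonical class, and a base curve must be
rational. By Lemma~\ref{lem:other}, we may assume that $X\to\IP^1$ has abelian
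surface fibres. Let $H$ be the image of $\La=\pi_1(X_b)$ in $G$. It is an
abelian normal subgroup, say $H=\La/\La'$.

The threefold $X'=\Xt/H$ is Calabi--Yau, with fundamental group $H$. Stein
factorisation gives it a fibration with the same general fibres as $X$. The
monodromy of this fibration acts on $\La/\La'$ by conjugation in $\pi_1(X')$,
and hence trivially. So \eqref{eq:constant} holds, and
Theorem~\ref{th:torsion}, applied to $X'$, gives $|H|\leq81$.

By \eqref{eq:pi1}, $G/H$ is a finite orbifold fundamental group of the sphere.
It is therefore cyclic, dihedral, $A_4$, $S_4$ or $A_5$.
Lemma~\ref{lem:multiple} bounds the cyclic and dihedral cases, and
Lemma~\ref{lem:235} excludes $A_5$.
\end{proof}

\section{Examples and applications}\label{sec:examples}

\begin{example}[The Gross--Popescu threefold]\label{ex:GP}
The threefold $V^1_{8,y}$ of \cite{GP} is simply-connected, and fibred by
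$(1,8)$-polarised abelian surfaces. It has exactly $64$ sections, and eight
singular fibres, all of type (a). For a geometrically simple surface with these
singular fibres, \eqref{eq:main} reads
\[
 n\leq\Big(9\cdot\frac{25}{28}\Big)^2=64.57\ldots~,
\]
so the estimate loses almost nothing here either. The group $\IZ_8^2$ acts
freely and preserves the fibres \cite{Schnell}. The quotient has $G=H=\IZ_8^2$.
\end{example}

\begin{example}[Transitions from fibred threefolds]
Conifold transitions and flops preserve the fundamental group. A hyperconifold
transition, which degenerates $X$ and then resolves it, replaces the group by a
quotient \cite{Davies}. The structure in Theorem~\ref{th:pi1} passes to
quotients. It therefore holds for every threefold reached by these operations
from a fibred one with finite fundamental group, whether or not the result is
fibred.

In particular, the method which produced $S_3$ can never produce $A_5$ or the
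binary icosahedral group from such a starting point. A threefold with either
group, if one exists, is not joined to any fibred threefold by conifold
transitions and flops.
\end{example}

\begin{example}[Beyond the Calabi--Yau case]
Let $A$ be as in Theorem~\ref{th:inequality}, over a curve $B$ of genus $g$.
Then $V^\Gamma=0$, and $H^1(B,\iota_*V)$ has dimension $c+8(g-1)$. By
\cite{Zucker}, it has a Hodge structure of weight two, with
\[
 h^{0,2}=h^1(B,\omega^\vee)\geq\deg\omega+2(g-1)~.
\]
Since $\omega$ is nef, we obtain $\mu\leq\deg\omega\leq c/2+2(g-1)$, and hence
\[
 |A(F)_{\rm tors}|\leq\max\Big\{16,\Big(12+\frac{48(g-1)}c\Big)^4\Big\}~.
\]
For instance, a non-constant, geometrically simple abelian surface over $\IC(t)$
has fewer than $12^4$ rational torsion points.
\end{example}

\end{document}
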